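# Galois degrees of special subvarieties and a polynomial André–Oort theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming GRH, Ullmo and Yafaev bounded from below the degree of the Galois orbit of a special subvariety, in terms of the centre of its Mumford–Tate group. We prove unconditionally that this degree is bounded above and below by powers of a discriminant attached to the whole group. We then prove a polynomial form of the André–Oort conjecture for every Shimura variety. The number and the Galois degrees of the maximal special subvarieties of a variety $V$ are bounded polynomially in $\deg V$ and the degree of its field of definition, independently of the height of $V$.

## 1. Introduction

### 1.1 Notation

Let $(G,\mathbf X)$ be a Shimura datum with $G$ adjoint, $X$ a component of $\mathbf X$, and $K\subset G(\mathbb A_f)$ a neat compact open subgroup. Put $\Gamma=G(\mathbb Q)^+\cap K$, $S=\Gamma\backslash X$ and $n=\dim S$. Let $\pi:X\to S$ be the quotient map. General Shimura varieties are treated in §7.3.

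Fix a number field $E$ over which the canonical model of $S$ is defined. Embed the Baily–Borel compactification $\overline S$ in $\mathbb P^\ell$ by pluricanonical forms $\varphi_0,\dots,\varphi_\ell$ defined over $E$. Subvarieties are closed and may be reducible. We write $\deg V$ for the sum of the degrees of the closures of the components of $V$. The *Galois degree* of a special subvariety $Z$ is
$$\mathfrak d(Z)=\deg\big(\mathrm{Gal}(\overline{\mathbb Q}/E)\cdot Z\big)=[E(Z):E]\,\deg Z .$$

Let $H$ be the generic Mumford–Tate group of $Z$, $M$ its derived group and $T$ its connected centre. Let $L_T$ be the splitting field of $T$, $K_T^m$ the maximal compact subgroup of $T(\mathbb A_f)$, and $K_T=K\cap T(\mathbb A_f)$. Put
$$d(T)=|\mathrm{disc}\,L_T|\cdot[K_T^m:K_T].$$

Gothic letters denote Lie algebras. Fix a $K$-stable lattice $\mathfrak g_{\mathbb Z}$ on which the Killing form is integral. For a rational subspace $\mathfrak l\subset\mathfrak g$, let $\Delta(\mathfrak l)$ be the absolute value of the determinant of the Killing form on $\mathfrak l\cap\mathfrak g_{\mathbb Z}$, with $\Delta(0)=1$. The *discriminant* of $Z$ is $\Delta(Z)=\Delta(\mathfrak h)$.

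Implied constants and the positive exponents $\kappa,\delta$ depend only on these fixed data and on any subscripts. They may change from line to line.

### 1.2 Previous results

Assuming GRH, Ullmo and Yafaev [UY, Theorem 2.19 and Remark 2.20] proved that for $T\ne1$, $K=\prod K_p$ and every $N$,
$$\mathfrak d(Z)\gg_N \prod_p\max\big(1,\,c\,[K^m_{T,p}:K_{T,p}]\big)\cdot(\log|\mathrm{disc}\,L_T|)^N ,\tag{1}$$
with a small constant $c>0$. They deduced that special subvarieties of bounded Galois degree involve only finitely many tori $T$ up to $\Gamma$-conjugacy [UY, Corollary 3.11]. This was a main input to the proof of André–Oort under GRH [KY].

For special *points*, the unconditional bound $\mathfrak d\gg d(T)^\delta$ is due to Tsimerman [Ts] for $\mathcal A_g$. In general it follows from Binyamini–Schmidt–Yafaev [BSY] and Pila–Shankar–Tsimerman [PST]. It completed the proof of André–Oort: every subvariety $V$ has finitely many maximal special subvarieties.

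In positive dimension, Daw, Javanpeykar and Kühne [DJK] bound $\deg Z$ from below in terms of a product of primes. Urbanik proves finiteness results for families of bounded degree [Ur1] and estimates degrees of Hodge loci [Ur2].

The best quantitative forms of André–Oort known to me are the following.

- Uniformity in $\deg V$, with no rate, follows from Scanlon [Sc]. See also Pila [Pi, Theorem 13.2].
- For $Y(1)^n$, Binyamini [Bi] bounds the discriminants of maximal special subvarieties polynomially in $\deg V$, the degree of the field of definition, and the logarithmic height of $V$.
- For diagonal hypersurfaces in $Y(1)^n$, Fowler [Fo] gives explicit bounds that are independent of the height and exponential in a power of the degree.
- For general $S$, Binyamini and Daw [BD] prove $\deg Z\ll(\deg V)^\kappa$ for each maximal special subvariety $Z$. This does not bound the number of such $Z$, their discriminants or their fields of definition.

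### 1.3 New results

All the following statements are unconditional.

**Theorem A.** *Every special subvariety $Z\subset S$ satisfies*
$$\Delta(Z)^\delta\ll\mathfrak d(Z)\ll\Delta(Z)^\kappa$$
*and*
$$\mathfrak d(Z)\gg\big(|\mathrm{disc}\,L_T|\cdot[K_T^m:K_T]\cdot\Delta(\mathfrak m)\big)^\delta .$$
*At most $O(\mathcal H^\kappa)$ special subvarieties have $\mathfrak d(Z)\le\mathcal H$.*

Compared with (1), GRH is removed, the logarithm is replaced by a power, and the derived group contributes. The case $T=1$ is included, and the order of growth is correct up to the exponent. In particular, in the alternative of [UY] between large Galois degree and equidistribution, every sequence of distinct special subvarieties falls in the first case.

**Theorem B (polynomial André–Oort).** *Let $V\subset S$ be a subvariety of degree $D$ defined over a number field $k\supset E$, and let $\varepsilon>0$. Then $V$ has*
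$$\ll_\varepsilon D^{\kappa_\varepsilon}[k:\mathbb Q]^{\varepsilon}$$
*maximal special subvarieties. Each of them satisfies*
$$\mathfrak d(Z)\ll_\varepsilon D^{\kappa_\varepsilon}[k:\mathbb Q]^{1+\varepsilon},\qquad \Delta(Z)\ll (D\,[k:\mathbb Q])^{\kappa}.$$

Taking $V$ to be a Galois orbit shows that a power of $D$ is necessary. Taking $V$ to be a special point shows that the exponent $1$ of $[k:\mathbb Q]$ is optimal. Since the height of $V$ does not appear, the theorem is, to my knowledge, new even for powers of the modular curve.

Theorem B follows from a count that requires no field of definition.

**Theorem C.** *Let $V\subset S$ be any complex subvariety of degree $D$. The number of maximal special subvarieties $Z$ of $V$ with $\mathfrak d(Z)\le\mathcal H$ is $\ll_\varepsilon D^{\kappa_\varepsilon}\mathcal H^\varepsilon$.*

There are two limitations. The constants are ineffective, because [BSY] relies on a Brauer–Siegel bound. Also, Theorem A has the index $[K_T^m:K_T]$ to a small power, whereas (1) has nearly its first power.

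Sections 3–5 prove Theorem A. We bound $\Delta(\mathfrak m)$ by a volume growth argument, and then cut $Z$ down to a special point with a transversal of small Galois degree. Section 6 proves a counting theorem of Pila–Wilkie type for special points, with a constant polynomial in $\deg V$. Section 7 combines the two.

## 2. Preliminaries

### 2.1 Quoted results

**(F1)** Let $P$ be a special point with Mumford–Tate group $T$. It has a lift to $X$ of bounded degree and multiplicative height $\ll d(T)^\kappa$ ([DO1, Theorem 1.4]; see [BSY, §2]). Its logarithmic Weil height satisfies $h(P)\ll_\varepsilon d(T)^\varepsilon$ [PST, Theorem 1.2]. Consequently $\mathfrak d(P)\gg d(T)^\delta$ [BSY, Theorem 1].

**(F2)** There is a semialgebraic fundamental set $\mathcal F=\mathcal C\,\mathcal U A_t\cdot o$, a finite union of Siegel sets, on which $\pi$ is definable in $\mathbb R_{\rm an,exp}$ [KUY]. Here $\mathcal C\subset G(\mathbb Q)^+$ is finite and $\mathcal U$ is bounded. The set $A_t$ lies in a maximal $\mathbb Q$-split torus, which is inverted by the Cartan involution at $o$. The sets $a^{-j}\mathcal Ua^j$ are uniformly bounded for $a\in A_t$ and $j=1,2$.

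**(F3)** Every maximal irreducible algebraic subvariety of $\pi^{-1}(V)$ maps onto a weakly special subvariety [KUY]. A weakly special subvariety containing a special point is special [Mo].

**(F4)** A weakly optimal subvariety of an irreducible variety $V$ has degree $\ll(\deg V)^\kappa$ [BD, Theorem 5]. This includes maximal weakly special subvarieties. By (F3), the bound therefore holds for maximal special subvarieties of any $V$.

**(F5)** Fix a polynomial vector field on an affine space. At a nonsingular point, a polynomial of degree $D$ either vanishes on the trajectory or vanishes along it to order $\ll D^\kappa$. The constants depend only on the dimension and the degree of the field [Ga].

**(F6)** Let $Y\subset[-1,1]^c$ be semialgebraic of dimension at most $j$, defined by polynomials whose degrees sum to $N$. Then $Y$ is covered by $\ll_{c,r}N^{\kappa_c}$ images of maps $(0,1)^j\to\mathbb R^c$ of $C^r$-norm $O_{c,r}(1)$ [BN, Theorem 1].

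We also use three classical facts. Galois conjugates of special subvarieties are special [Mi, Or]. One has $\deg Z=\int_Z\omega^{\dim Z}$, where the Kähler form $\omega$ is given by a fixed multiple of the Killing form [Mu]. Semisimple subalgebras of $\mathfrak g_{\mathbb R}$ form finitely many conjugacy classes [Ri].

### 2.2 Three standard tools

**Bézout's inequality.** Let $Y$ be an irreducible projective variety with a nef line bundle $\mathcal L$. Let $W_i$ be the components of the common zero set of any family of sections of line bundles numerically equivalent to $\mathcal L^d$. Then
$$\sum_i d^{\dim W_i}\deg_{\mathcal L}W_i\le d^{\dim Y}\deg_{\mathcal L}Y .$$
This follows by cutting with one nonzero section and inducting on the dimension. Recall also that a variety of degree $D$ in $\mathbb P^\ell$ is the zero set of forms of degree $D$.

**The height principle.** A fixed semialgebraic map defined over $\overline{\mathbb Q}\cap\mathbb R$ sends points of bounded degree and multiplicative height at most $B$ to points of bounded degree and height $\ll B^\kappa$. Indeed, by quantifier elimination, each coordinate of the value is a root of a nonzero specialisation of one of finitely many fixed polynomials. In particular, the choice of algebraic realisation of $X$ in (F1) does not matter.

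**Covolumes.** Let a lattice carry an integral symmetric form $\langle\,,\rangle$. Let $\vartheta$ be an involution of its real span that preserves the form and makes $\langle v,\vartheta v\rangle$ positive definite. For a $\vartheta$-stable rational subspace $U$, the absolute determinant $\Delta(U)$ is the square of the Euclidean covolume of the lattice in $U$. It is thus a positive integer. For two such subspaces, the usual inequality for covolumes gives
$$\Delta(U\cap U')\,\Delta(U+U')\le\Delta(U)\,\Delta(U').\tag{2}$$

### 2.3 Special subvarieties in the Lie algebra

For $x\in X$, let $\mathfrak g_{\mathbb R}=\mathfrak k_x\oplus\mathfrak p_x$ be the Cartan decomposition. We identify $x$ with the element of $\mathfrak g_{\mathbb R}$ whose adjoint action is zero on $\mathfrak k_x$ and is the complex structure on $\mathfrak p_x$. Thus $X\subset\mathfrak g_{\mathbb R}$ is an adjoint orbit.

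The Cartan involution is $\theta_x=\exp(\pi\,\mathrm{ad}\,x)$. It defines a norm $|\cdot|_x$ on $\mathfrak g_{\mathbb R}$ and its tensor spaces. The Hodge homomorphism of $x$ factors through a subgroup $L$ exactly when $x\in\mathfrak l_{\mathbb R}$. We write $\mathfrak{mt}(x)$ for the Lie algebra of the Mumford–Tate group of $x$.

For a rational subspace $\mathfrak l$, let $v_{\mathfrak l}$ generate the top exterior power of $\mathfrak l\cap\mathfrak g_{\mathbb Z}$, and put $\mathrm{ht}(\mathfrak l)=|v_{\mathfrak l}|_o$. Then $\Delta(\mathfrak l)\ll\mathrm{ht}(\mathfrak l)^2$, and $O(B^\kappa)$ subspaces have height at most $B$. By the height principle, heights grow at most polynomially when we form sums, centres, centralisers, derived algebras, or rational ideals of semisimple algebras.

**Lemma 1.** *Let $L\subset G$ be a connected $\mathbb Q$-subgroup such that $X_L:=X\cap\mathfrak l_{\mathbb R}$ is nonempty.*

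*(a) The algebra $\mathfrak l_{\mathbb R}$ is $\theta_x$-stable for $x\in X_L$, the group $L$ is reductive, and $X_L$ is one orbit of $L^{\rm der}(\mathbb R)^+$.*

*(b) Let $H$ be the smallest $\mathbb Q$-subgroup with $X_L\subset\mathfrak h_{\mathbb R}$, and put $M=H^{\rm der}$. Then $H$ is normal in $L$, $X_H=X_L$, and $M$ has no compact $\mathbb Q$-simple factor. The variety $Z=\pi(X_H)$ is special with generic Mumford–Tate group $H$, and all special subvarieties arise in this way. For every $x\in X_H$ we have $\mathfrak h=\mathfrak m+\mathfrak{mt}(x)$.*

*(c) The stabiliser of $X_H$ in $\Gamma$ is $\Gamma\cap M(\mathbb Q)$. The quotient of $X_H$ by it is the normalisation of $Z$.*

We call $X_H$ a *lift* of $Z$.

*Proof.* (a) We have $\theta_x\in L(\mathbb R)$, which gives stability and hence reductivity. Let $y\in X_L$, and write $y=\exp(Y)x$ with $Y\in\mathfrak p_x$. Then $\exp(2Y)=\theta_y\theta_x\in L(\mathbb R)$. Since $\mathrm{ad}\,Y$ is diagonalisable over $\mathbb R$ and $L$ is algebraic, $Y\in\mathfrak l_{\mathbb R}$. So $L(\mathbb R)^+$ is transitive, and its centre acts trivially.

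(b) The Zariski dense subgroup $L(\mathbb Q)\cap L(\mathbb R)^+$ preserves $X_L$, so it normalises $H$. Points of $X_H$ project to zero in compact simple factors, so minimality excludes compact $\mathbb Q$-simple factors. Thus $H$ defines a Shimura subdatum. The converse is [UY, Lemma 2.1]. Finally, the real Lie algebra of $M\cdot\mathrm{MT}(x)$ contains $M(\mathbb R)^+x=X_H$.

(c) The stabiliser lies in the normaliser $N_G(H)$. The group $N_G(H)(\mathbb R)\cap G(\mathbb R)^+$ acts on $X_H$ with compact stabilisers, and $M(\mathbb R)^+$ acts transitively. So $(N_G(H)/M)(\mathbb R)$ is compact. The image of $\Gamma\cap N_G(H)$ in it is finite, hence trivial by neatness. The map from the smooth quotient to $Z$ is finite and generically injective. ∎

## 3. Reduction theory and the upper bound

The next lemma is a quantitative form of an argument of Borel and Harish-Chandra [BHC]. Related estimates appear in [DO2] and [Ur2].

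**Lemma 2.** *If a rational subspace $\mathfrak l$ is $\theta_x$-stable for some $x\in\mathcal F$, then $\mathrm{ht}(\mathfrak l)\ll\Delta(\mathfrak l)$.*

*Proof.* Write $x=go$ with $g=cua$ as in (F2), and take norms at $o$. Put $v=v_{\mathfrak l}$, $v'=c^{-1}v$ and $w=g^{-1}v$. Then $\theta_ow=\pm w$ and $|w|^2=\Delta(\mathfrak l)$. Since $\theta_o$ is an isometry that inverts $a$,
$$|v|\asymp|aw|=|a^{-1}w|\asymp|a^{-2}v'|,\qquad |w|\asymp|a^{-1}v'| .$$
The weight components $v'_\chi$ of $v'$ under the split torus are rational with bounded denominators. Each is therefore zero or of norm $\gg1$. Hence
$$\chi(a)^{-2}|v'_\chi|\ll\big(\chi(a)^{-1}|v'_\chi|\big)^2\ll|w|^2 .$$
Sum over $\chi$. ∎

**Lemma 3.**

*(a) If $\mathfrak t$ is the Lie algebra of a $\mathbb Q$-torus and $x\in X\cap\mathfrak t_{\mathbb R}$, then $x$ has bounded degree, and $x$ and $\mathfrak{mt}(x)$ have height $\ll\mathrm{ht}(\mathfrak t)^\kappa$.*

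*(b) A special point $P$ satisfies $\Delta(P)\ll\mathfrak d(P)^\kappa$. Its lifts in $\mathcal F$ have height $\ll\Delta(P)^\kappa$.*

*(c) Every special subvariety satisfies $d(T)\ll\Delta(Z)^\kappa$.*

*Proof.* By Lemma 1, $x$ is the only point of $X\cap\mathfrak t_{\mathbb R}$, so the height principle applies to it. The rational cocharacter space of a Mumford–Tate torus is spanned by the conjugates of the Hodge cocharacter. So $\mathfrak{mt}(x)_{\overline{\mathbb Q}}$ is spanned by the Galois conjugates of $x$, and its height is polynomially bounded in that of $x$. This proves (a). Together with (F1) and Lemma 2, it also proves (b).

For (c), choose a lift of $Z$ meeting $\mathcal F$. This does not change $d(T)$, and Lemma 2 gives $\mathrm{ht}(\mathfrak t)\ll\Delta(Z)^\kappa$. Let $\mathcal A\subset\mathrm{End}(\mathfrak g)$ be the unital algebra generated by $\mathrm{ad}\,\mathfrak t$. It consists of the operators that are scalar on each weight space of $T$. It is therefore an étale algebra with splitting field $L_T$, and $T\subset\mathcal A^\times$.

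The order $\mathcal O=\mathcal A\cap\mathrm{End}(\mathfrak g_{\mathbb Z})$ contains a $\mathbb Q$-basis of $\mathcal A$ consisting of matrices of norm $\ll\Delta(Z)^\kappa$. So its discriminant $f^2|\mathrm{disc}\,\mathcal A|$ is $\ll\Delta(Z)^\kappa$, where $f$ is its index in the maximal order. This bounds $|\mathrm{disc}\,L_T|$.

The group $K_T^m$ lies in the units of the completed maximal order. Its elements congruent to $1$ modulo $f$ form a subgroup of index at most $f^{\dim\mathcal A}$. This subgroup preserves $\mathfrak g_{\mathbb Z}\otimes\widehat{\mathbb Z}$, and $K$ has fixed finite index in the stabiliser of that lattice. So $[K_T^m:K_T]\ll f^{\dim\mathcal A}$. ∎

**Proposition 4.** *At most $O(\mathcal H^\kappa)$ special subvarieties have $\Delta(Z)\le\mathcal H$. Moreover $\mathfrak d(Z)\ll\Delta(Z)^\kappa$.*

*Proof.* A lift $X_H$ is determined by $\mathfrak h$, and $\mathrm{ht}(\mathfrak h)\ll\Delta(Z)$ if it meets $\mathcal F$. This proves the first claim. It also shows that $Z$ is covered by $O(\Delta(Z)^\kappa)$ sets of the form $\pi(X_H\cap\mathcal F)$.

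Each of these sets has volume $O(1)$. To see this, cover a normal crossings compactification of $S$ by finitely many relatively compact semialgebraic coordinate polydiscs. By the Schwarz lemma, $\omega$ is bounded on each by a multiple of the product Poincaré form. The Poincaré volume of a $j$-dimensional complex submanifold is bounded in terms of the number of isolated points in the fibres of its projections to $j$ coordinates. Our sets lie in one definable family, so these numbers are uniformly bounded. Hence $\deg Z\ll\Delta(Z)^\kappa$.

The reflex field of the subdatum defined by $H$ has bounded degree [UY, Lemma 2.5]. If $\sigma$ fixes this field and $E$, then $\sigma Z$ is the image of $X_H\times\{a\}$ for some $a\in H(\mathbb A_f)$. As $\sigma Z\subset S$, we can write $a=qk$ with $q\in G(\mathbb Q)^+$ and $k\in K$. Then $\sigma Z=\pi(q^{-1}X_H)$ and $q^{-1}\mathfrak h_{\mathbb A_f}=k\,\mathfrak h_{\mathbb A_f}$. Since $k$ preserves the lattice and the Killing form, $\Delta(\sigma Z)=\Delta(Z)$. The first claim now gives $[E(Z):E]\ll\Delta(Z)^\kappa$. ∎

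## 4. The derived group

Comparisons between volume and discriminant are known for semisimple adelic periods [EMMV, ELMW]. We give a direct geometric proof of the version we need.

**Lemma 5.** *Let $\mathsf M$ be a nontrivial connected adjoint semisimple real Lie group without compact factors, with symmetric space $Y$. Let $\Lambda\subset\mathsf M$ be a torsion-free lattice with $\mathrm{vol}(\Lambda\backslash Y)=v$. There are $y\in Y$ and $R\ll_{\mathsf M}\log(2+v)$ such that the elements $\gamma\in\Lambda$ with $\mathrm{dist}(y,\gamma y)\le2R$ generate a Zariski dense subgroup.*

*Proof.* Constants in this proof depend only on $\mathsf M$. By the Kazhdan–Margulis theorem [KM], we can choose $y$ such that the unit ball about it in $\Lambda\backslash Y$ has volume $\gg1$. Let $R\ge1$ be an integer, and suppose that the subgroup $\Lambda'$ generated by these elements is not Zariski dense. We must show that $R\ll\log(2+v)$.

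Let $W$ be the sum of the nontrivial irreducible constituents of $\bigwedge^\bullet\mathrm{Lie}\,\mathsf M\oplus\mathrm{Sym}^2\,\mathrm{Lie}\,\mathsf M$. We claim that $\Lambda'$ preserves a line $\mathbb Rw\subset W$. Let $\mathfrak l$ be the Lie algebra of its Zariski closure. If $\mathfrak l$ is not an ideal, project its top exterior power to $W$. If $\mathfrak l$ is a proper ideal, then $\Lambda'$ has finite image in some simple factor, and so fixes a positive definite symmetric tensor of that factor. This tensor is not $\mathsf M$-invariant, and we project it to $W$.

Put $\phi(y')=\log|w|_{y'}^2$. The group $\Lambda'$ changes $\phi$ by additive constants, so $\nabla\phi$ descends to $\Lambda'\backslash Y$. Also $|\nabla\phi|\le C$. If $(e_i)$ is an orthonormal basis of $\mathfrak p_{y'}$, then at $y'$
$$\operatorname{div}\nabla\phi=4\sum_i\frac{|e_iw|^2|w|^2-(e_iw,w)^2}{|w|^4}.$$
This vanishes only if $w$ is an eigenvector of all of $\mathfrak p_{y'}$. That space generates the Lie algebra, so $w$ would be invariant, which is impossible in $W$. By homogeneity and compactness of the unit sphere of $W$, we get $\operatorname{div}\nabla\phi\ge c>0$.

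Let $V(r)$ be the volume of the ball of radius $r$ about $y$ in $\Lambda'\backslash Y$. Integrate by parts against a $1$-Lipschitz cutoff equal to $1$ on this ball and to $0$ outside the ball of radius $r+1$. This gives
$$cV(r)\le C\big(V(r+1)-V(r)\big).$$
So $V(R)\gg(1+c/C)^{R-1}$. By the definition of $\Lambda'$, the ball of radius $R$ injects into $\Lambda\backslash Y$. Hence $V(R)\le v$. ∎

**Proposition 6.** *Every special subvariety satisfies $\Delta(\mathfrak m)\ll(\deg Z)^\kappa$.*

*Proof.* We may assume $M\ne1$. The group $\Gamma\cap M(\mathbb R)^+$ embeds as a lattice in the product $\mathsf M$ of the noncompact factors of $M^{\rm ad}(\mathbb R)^+$. By Lemma 1(c), its covolume is $\ll\deg Z$. All constants are uniform, because $\mathfrak m_{\mathbb R}$ lies in one of finitely many conjugacy classes.

Lemma 5 gives $y\in X_H$ and a symmetric set of elements $\gamma_j\in\Gamma\cap M(\mathbb Q)$ that generate a group with dense image in $\mathsf M$. Their operator norms at $y$ are $\ll(\deg Z)^\kappa$.

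This group is Zariski dense in $M$. Indeed, the Lie algebra $\mathfrak l$ of its closure is rational, and $\mathfrak l_{\mathbb R}$ surjects onto the noncompact part $\mathfrak m^{nc}$ of $\mathfrak m_{\mathbb R}$. The surjection splits by Levi's theorem, and $\mathfrak m^{nc}$ has no nonzero homomorphism to a compact algebra. So $\mathfrak l_{\mathbb R}\supset\mathfrak m^{nc}$. Since $M$ has no compact $\mathbb Q$-simple factor, $\mathfrak l=\mathfrak m$.

Let $\rho$ be the representation of $G$ on $\mathcal T=\bigoplus_{0\le j\le r}\mathfrak g^{\otimes j}$. By Chevalley's theorem and the finiteness of conjugacy classes, we can fix $r\ge 1$, independently of $M$, so that $\mathfrak m$ is the annihilator of $\mathcal T^M$ in $\mathfrak g$.

Let $\mathcal A\subset\mathrm{End}(\mathcal T)$ be the unital algebra generated by $d\rho(\mathfrak m)$. Each element of $\mathcal A$ acts on $\mathcal T^M$ by a scalar, and $d\rho(\mathfrak g)$ kills $\mathfrak g^{\otimes0}$. Hence
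$$\mathcal A\cap d\rho(\mathfrak g)=d\rho(\mathfrak m).$$

Apply (2) in the lattice $\mathrm{End}(\mathcal T_{\mathbb Z})$, with the trace form and the involution given by the adjoint at $y$. Both $\mathcal A$ and $d\rho(\mathfrak g)$ are stable under this involution. The trace form pulls back to a fixed multiple of the Killing form, so $\Delta(\mathfrak m)\ll\Delta(\mathcal A)$.

By density, $\mathcal A$ is generated by the $\rho(\gamma_j)$. It is therefore spanned by words of length at most $\dim\mathrm{End}(\mathcal T)$ in them. These words are integral, with norm $\ll(\deg Z)^\kappa$ at $y$. Hence $\Delta(\mathcal A)\ll(\deg Z)^\kappa$. ∎

## 5. Transversals and the proof of Theorem A

**Lemma 7.** *Let $L$ be as in Lemma 1. There is a $\mathbb Q$-torus $T'\subset L$ with $X_{T'}\neq\emptyset$ and $\mathrm{ht}(\mathfrak t')\ll\mathrm{ht}(\mathfrak l)^\kappa$. Moreover $\Delta(\pi(X_L))\ll\mathrm{ht}(\mathfrak l)^\kappa$.*

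*Proof.* Put $B=\mathrm{ht}(\mathfrak l)$. Choose a Cartan subalgebra of $\mathfrak l_{\mathbb R}$ containing a point of $X_L$. The $L(\mathbb R)^+$-conjugates of its regular elements form a union of connected components of the regular semisimple set.

In a reduced integral basis of $\mathfrak l$, the regular semisimple set is the complement of a hypersurface of bounded degree and height $\ll B^\kappa$. By semialgebraic choice and the height principle, each component contains a ball with centre of norm $\ll B^\kappa$ and radius $\gg B^{-\kappa}$. It therefore contains a rational point of height $\ll B^\kappa$. Take such a point in one of our components, and let $\mathfrak t'$ be its centraliser in $\mathfrak l$. Then $\mathfrak t'$ has the required height, and $\mathfrak t'_{\mathbb R}$ contains a point $x'\in X_L$.

In the notation of Lemma 1, $\mathfrak h=\mathfrak m+\mathfrak{mt}(x')$, and $\mathfrak m$ is an ideal of $\mathfrak l^{\rm der}$. Lemma 3(a) gives $\mathrm{ht}(\mathfrak h)\ll B^\kappa$. ∎

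Let $M$ be the derived group attached to some lift of a special subvariety, and let $C$ be its connected centraliser in $G$. The Lie algebra of $MC$ is $\mathfrak m\oplus\mathfrak c$. By Lemma 1,
$$X_{MC}=X_1+X_2\cong X_1\times X_2,$$
where $X_1\subset\mathfrak m_{\mathbb R}$ is an $M(\mathbb R)^+$-orbit and $X_2\subset\mathfrak c_{\mathbb R}$ is a $C(\mathbb R)^+$-orbit. Every lift $X_H$ with $H^{\rm der}=M$ has the form $X_1+x_2$.

**Lemma 8.** *There is $a_1\in X_1$ with the following properties.*

*(a) The variety $Z'=\pi(a_1+X_2)$ is special, and $\mathfrak d(Z')\ll\mathrm{ht}(\mathfrak m)^\kappa$. Its normalisation is $S_2=(\Gamma\cap C(\mathbb Q))\backslash X_2$.*

*(b) If $X_H=X_1+x_2$ is a lift of a special subvariety $Z$ with $H^{\rm der}=M$, then $P_Z=\pi(a_1+x_2)$ is a special point, and*
$$\mathfrak d(P_Z)\ll\mathrm{ht}(\mathfrak m)^\kappa\,\mathfrak d(Z),\qquad\Delta(Z)\le\Delta(\mathfrak m)\,\Delta(P_Z).$$

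*Proof.* Apply Lemma 7 to $MC$, and write $X_{T'}=\{a_1+a_2\}$. Put $L'=T'C$. Then $X_{L'}=a_1+X_2$ and $\mathrm{ht}(\mathfrak l')\ll\mathrm{ht}(\mathfrak m)^\kappa$. Lemma 7 and Proposition 4 bound $\mathfrak d(Z')$. Since $L'^{\,\rm der}\subset C\subset L'$, Lemma 1(c) shows that the stabiliser of $X_{L'}$ in $\Gamma$ is $\Gamma\cap C(\mathbb Q)$. This proves (a).

The intersection $X_H\cap X_{L'}$ is the single point $x=a_1+x_2$. It is special by Lemma 1, applied to $(H\cap L')^0$. It gives an isolated point of the fibre product over $S$ of the normalisations of $Z$ and $Z'$.

In the product of the normalisations of the closures of $Z$ and $Z'$, the fibre product is cut out by sections of $\mathcal O(1,1)$. By Bézout it has $\ll\deg Z\deg Z'$ isolated points. Their images in $S$ are permuted by the absolute Galois group of $E(Z)E(Z')$. Hence $\mathfrak d(P_Z)\ll\mathfrak d(Z)\,\mathfrak d(Z')$.

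The last inequality is (2), applied to $\mathfrak h=\mathfrak m+\mathfrak{mt}(x)$ with the involution $-\theta_x$. ∎

*Proof of Theorem A.* The upper bound is in Proposition 4. For the lower bound, choose a lift of $Z$ meeting $\mathcal F$. Lemma 2 and Proposition 6 give
$$\mathrm{ht}(\mathfrak m)\ll\Delta(\mathfrak m)\ll(\deg Z)^\kappa.\tag{3}$$
Lemmas 8 and 3(b) now give
$$\Delta(Z)\le\Delta(\mathfrak m)\Delta(P_Z)\ll(\deg Z)^\kappa\,\mathfrak d(P_Z)^\kappa\ll\mathfrak d(Z)^\kappa .$$
The remaining assertions follow from this, Lemma 3(c), and Propositions 4 and 6. ∎

## 6. Counting special points with polynomial dependence on the degree

An *algebraic arc* is a nonconstant holomorphic germ $t\mapsto x(t)\in X$ whose image lies in an algebraic curve of the compact dual $\check X$. A point $s\in V$ is *rigid in $V$* if there is no algebraic arc in $\pi^{-1}(V)$ with $\pi(x(0))=s$.

**Proposition 9.** *Let $V\subset S$ be a complex subvariety of degree at most $D$. The number of special points $P$ that are rigid in $V$ and have $\mathfrak d(P)\le\mathcal H$ is $\ll_\varepsilon D^{\kappa_\varepsilon}\mathcal H^\varepsilon$.*

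We first show that, near most Galois conjugates of a rigid point, the equations of $V$ cannot all be very small along an algebraic arc. This lets us replace $\pi^{-1}(V)$, at each step of the Pila–Wilkie induction [PW], by a nearby semialgebraic set of polynomial degree.

Several ideas are borrowed. The combination of multiplicity estimates with an arithmetic Nullstellensatz comes from [Bi]. Averaging over conjugates comes from [BSY]. Counting points near a set follows Habegger [Ha]. Interpolating at the special points to eliminate the height of $V$ is also used in [Fo].

### 6.1 Differential equations

Use the Harish-Chandra embedding $X\subset\mathbb C^n\subset\check X$ based at a special point. Then $X$ is the unit ball of a norm $\|\cdot\|$. The forms $\varphi_i$ become holomorphic functions on $X$ of moderate growth:
$$|\varphi_i(z)|\ll(1-\|z\|)^{-\kappa}.\tag{4}$$

Let $\mathcal P=\Gamma\backslash(X\times G(\mathbb C))$ be the standard principal bundle. It has maps $\mathrm{pr}:\mathcal P\to S$ and $\beta:\mathcal P\to\check X$, where $\beta[x,g]=g^{-1}x$. The images of the sets $X\times\{g\}$ are the leaves of a flat connection with regular singularities. The bundle, the connection and $\beta$ are algebraic and defined over a number field ([Mi, Chapter III]; see [BSY, §4]). Put $\iota(x)=[x,1]$.

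Cover $S$ by finitely many affine open sets $S_a$ over $\overline{\mathbb Q}$ that trivialise the vector bundle associated with $\mathfrak g$. Fix affine coordinates on each. A point $p$ above $S_a$ determines a frame of this bundle, with matrix $\Pi(p)$. The variety
$$U_a=\{p\in\mathrm{pr}^{-1}(S_a):\beta(p)\in\mathbb C^n\}$$
is embedded as a closed subset of affine space by $(\mathrm{pr},\Pi,\Pi^{-1},\beta)$.

The map $\beta$ is a local isomorphism on each leaf. So the fields $\partial/\partial z_j$ lift to regular vector fields $\partial_j$ on $U_a$ tangent to the leaves. Evaluating $\varphi_i$ on the appropriate power of $\partial_1\wedge\dots\wedge\partial_n$ gives regular functions $\tilde\varphi_i$ on $U_a$, with
$$\mathrm{pr}=[\tilde\varphi_0:\dots:\tilde\varphi_\ell],\qquad\tilde\varphi_i\circ\iota=\varphi_i .$$
Extend the $\partial_j$ and $\tilde\varphi_i$ polynomially to the ambient affine space. Enlarge $E$ so that it contains $\sqrt{-1}$ and all these data are defined over it. This changes $\mathfrak d$ by a bounded factor.

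**Lemma 10.** *Let $x\in\mathcal F$. Suppose that $\pi(x)\in S_a$ has coordinates of absolute value at most $e^N$, where $N\ge2$. Then $1-\|x\|\gg N^{-\kappa}$, and the coordinates of $\iota(x)$ have absolute value at most $e^{O(N)}$.*

*Proof.* We follow [BSY, §4]. Cover a normal crossings compactification of $S_a$ by finitely many relatively compact semialgebraic coordinate polydiscs. Cut their intersections with $S_a$ into simply connected sectors. By (F2), $\mathcal F$ meets only finitely many lifts of each sector. The Łojasiewicz inequality shows that the local equations $q_j$ of the boundary satisfy $|q_j(\pi(x))|\ge e^{-O(N)}$.

On each of these lifts, regularity of the connection gives $|\Pi(\iota(x))^{\pm1}|\ll\prod|q_j|^{-\kappa}$. This proves the second assertion.

The inverse of $\pi$ on the lift extends holomorphically to the universal cover of the punctured polydisc, which is a product of half-planes and discs. In the half-planes, our point has bounded real parts and imaginary parts $O(N)$. It is thus at Kobayashi distance $O(\log N)$ from a fixed point. Holomorphic maps do not increase this distance, so $\operatorname{artanh}\|x\|\ll\log N$. ∎

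### 6.2 A lower bound along algebraic arcs

Fix integers $c\ge2n$ and $b\ge1$. Define $\lambda:\mathbb C^c\to\mathbb C^n$ by $\lambda_j(w)=w_j+\sqrt{-1}\,w_{n+j}$. For a tuple $R=(R_1,\dots,R_{c-1})$ of polynomials of degree at most $b$ in $w$, define a vector field by
$$\xi_R(f)=\det\frac{\partial(R_1,\dots,R_{c-1},f)}{\partial(w_1,\dots,w_c)} .$$
Where $\xi_R\ne0$, its trajectories lie in smooth algebraic curves, namely the level sets of $R$.

Below, the height of a tuple of algebraic numbers means its joint affine logarithmic Weil height.

**Lemma 11.** *For $D,h\ge2$ there is $N$, with $Dh\le N\ll_{b,c}(Dh)^{\kappa_{b,c}}$, with the following property.*

*Let $f_1,\dots,f_r$ be linearly independent forms of degree $D$ whose coefficients are algebraic of height at most $h$. Let $s\in S(\overline{\mathbb Q})$ have height at most $h$ and be rigid in the zero set of the $f_i$ in $S$. For $\sigma$ in a subset of $\mathrm{Gal}(\overline{\mathbb Q}/E)$ of Haar measure at least $1/2$, the following hold. Here $x\in\mathcal F$ is any lift of $\sigma s$, and $F_i=(\sigma f_i)(\varphi_0,\dots,\varphi_\ell)$.*

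*(a) We have $\|x\|\le1-3/N$, and $|F_i(z)|\le e^N$ for $\|z\|\le1-1/N$.*

*(b) Suppose that the coefficients of $R$ and the coordinates of $w$ have absolute value at most $e^h$. Suppose also that $\lambda(w)=x$ and $\max_j|\xi_R(\lambda_j)(w)|\ge e^{-h}$. Let $w(t)$ be the trajectory of $\xi_R$ through $w$. Then for some $i$ and some $k\le N$,*
$$\Big|\frac{d^k}{dt^k}F_i\big(\lambda(w(t))\big)\Big|_{t=0}\ \ge e^{-N}.$$

*Proof.* Constants in this proof may depend on $b$ and $c$. Choose $S_a$ containing $s$. Work in the affine space with coordinates $(R,w,v,p)$, where $v\in\mathbb C^n$ and $p$ lies in the ambient space of $U_a$. Its dimension is bounded. Consider the vector field and functions
$$\eta=\xi_R+\sum_j\xi_R(\lambda_j)\,\partial_j,\qquad\tilde f_i=f_i(\tilde\varphi_0,\dots,\tilde\varphi_\ell).$$
Let $N_0\ll D^\kappa$ be the multiplicity bound from (F5). We claim that the system
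$$p\in U_a,\qquad\mathrm{pr}(p)=s,\qquad\sum_jv_j\,\xi_R(\lambda_j)(w)=1,\qquad\eta^k\tilde f_i=0\quad(0\le k\le N_0,\ i\le r)\tag{5}$$
has no complex solution.

At a solution, $\eta$ is nonsingular, so all $\tilde f_i$ vanish along its trajectory. The component $p(t)$ stays in a leaf, say $p(t)=[x(t),g]$, and
$$g^{-1}x(t)=\beta(p(t))=\lambda(w(t))+\text{constant}.$$
By the third condition in (5), $x(t)$ is nonconstant. It is therefore an algebraic arc through a lift of $s$ on which all the $f_i$ vanish. This contradicts rigidity and proves the claim.

Write (5) as polynomial equations $e_\mu=0$. Their number and degrees are $\ll D^\kappa$, and their coefficients have height $\ll D^\kappa h$. The effective Nullstellensatz [Ko] gives an identity
$$1=\sum_\mu g_\mu e_\mu,\qquad \deg g_\mu\ll D^\kappa.\tag{6}$$
This is a linear system of size $\ll D^\kappa$ in the coefficients of the $g_\mu$. By Cramer's rule, we may choose them algebraic of height $\ll D^\kappa h$.

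For any algebraic tuple $\alpha$, the mean over $\sigma$ of $\log^+\max|\sigma\alpha|$ is at most $[E:\mathbb Q]$ times the height of $\alpha$. So for a set of $\sigma$ of measure at least $1/2$, the coordinates of $\sigma s$ and the coefficients of all $\sigma f_i$ and $\sigma g_\mu$ have absolute value at most $e^{N_1}$, where $N_1\ll D^\kappa h$. For these $\sigma$, part (a) follows from Lemma 10 and (4), once $N$ is a large enough power of $Dh$.

For (b), conjugate (6) by $\sigma$ and evaluate it at $(R,w,v,\iota(x))$. Here $v$ is chosen with $|v|\le e^h$ to satisfy the third condition in (5). Only the terms coming from the $\eta^k\tilde f_i$ remain. By Lemma 10, their multipliers have absolute value at most $\exp(O(D^\kappa h))$. Along this trajectory $p(t)=\iota(\lambda(w(t)))$, so the values of the conjugates of $\eta^k\tilde f_i$ are exactly the derivatives in (b). One of them must have absolute value at least $e^{-N}$. ∎

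### 6.3 Integer points near a semialgebraic set

**Lemma 12.** *Given $1\le m\le c$ and $\varepsilon>0$, there are $d$ and $A$ with the following property. Let $B\ge2$ be an integer. Let $Y\subset[-2B,2B]^c$ be semialgebraic of dimension less than $m$, defined by polynomials whose degrees sum to $N$. Let $Y'\subset\mathbb R^m$ be a coordinate projection of $Y$.*

*Then the integer points within distance $B^{-A}$ of $Y'$ lie on $\ll N^\kappa B^\varepsilon$ hypersurfaces. Each is defined by a nonzero integer polynomial of degree at most $d$ with coefficients $\ll B^\kappa$. The constants depend only on $c$ and $\varepsilon$.*

*Proof.* If $m=1$, then $Y$ has $\ll N^\kappa$ points and the claim is clear. It is also clear for bounded $B$. So assume that $m\ge2$ and $B$ is large.

By (F6), cover $Y'/2B$ by $\ll_rN^\kappa$ maps $\psi:(0,1)^{m-1}\to\mathbb R^m$ of bounded $C^r$-norm. Divide each domain into $O(B^\varepsilon)$ cubes of side $\rho=B^{-\varepsilon/m}$.

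Put $\mu=\binom{m+d}{m}$. For $\mu$ points $t_i$ in one cube, form the determinant of the monomials of degree at most $d$ at the points $\psi(t_i)$. For $r$ large in terms of $d$, the Bombieri–Pila estimate [BP, PW] bounds it by $O(\rho^e)$, with $e\gg_m\mu^{m/(m-1)}$. Thus $e/(d\mu)\to\infty$ as $d\to\infty$. Choose $d$ with $\varepsilon e/m\ge d\mu+1$, and put $A=d\mu+1$.

Suppose that integer points $y_i$ lie within $B^{-A}$ of $2B\psi(t_i)$. The corresponding determinant at the points $y_i/2B$ is $O(B^{-d\mu-1})$. It is an integer multiple of $(2B)^{-d\mu}$, so it vanishes. All the integer points associated with one cube therefore lie on one hypersurface of degree at most $d$. Cramer's rule bounds its coefficients. ∎

### 6.4 Proof of Proposition 9

Assume $D,\mathcal H\ge2$. Let $\Sigma$ be the set of points to be counted. It is finite by Theorem A. Let $h_0$ be the maximum of $2$, $\log\mathcal H$ and the heights of its points. By Theorem A and (F1),
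$$h_0\ll_{\varepsilon'}\mathcal H^{\varepsilon'}\qquad\text{for every }\varepsilon'>0.\tag{7}$$

**Step 1: equations of small height.** The space of forms of degree $D$ vanishing on $\Sigma$ is defined by vanishing at no more than $\binom{D+\ell}{\ell}$ of these points. By Cramer's rule, it has a basis $f_1,\dots,f_r$ of height $\ll D^\kappa h_0$. Since $V$ is cut out by forms of degree $D$, the zero set of the $f_i$ in $S$ lies in $V$. Every point of $\Sigma$ is thus rigid in this zero set.

**Step 2: encoding the points.** Every Galois conjugate of a point of $\Sigma$ is special, of Galois degree at most $\mathcal H$. Choose a lift $x\in\mathcal F$ of it, and let $u_1,\dots,u_{2n}$ be the real and imaginary parts of the coordinates of $x$. By Lemma 3, these have degree at most a constant $e_0$ and multiplicative height $\ll\mathcal H^\kappa$.

Following Pila, record the integer coefficients $y_{ik}$, $0\le k\le e_0$, of their minimal polynomials. This gives a point
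$$w=(u,y)\in[-B,B]^c,\qquad c=2n(e_0+2),$$
with $\lambda(w)=x$. Here $B\asymp\mathcal H^\kappa$ is an integer, and this $\kappa$ does not depend on $\varepsilon$. The polynomials
$$Q_i=\sum_ky_{ik}u_i^k\qquad(1\le i\le2n)\tag{8}$$
vanish at $w$, and $\partial Q_i/\partial u_i$ does not.

From now on, constants may depend on $\varepsilon$. The tuples $R$ used below have degree at most some $b=O(1)$ and coefficients of size $B^{O(1)}$. These bounds depend only on the constants in Lemma 12, and not on $N$.

Apply Lemma 11 with this $b$ and with $h=C D^\kappa h_0$, where $C$ is a sufficiently large constant. By averaging, a single $\sigma$ satisfies its conclusion for at least half the points of $\Sigma$. Fix this $\sigma$, and let $\Omega$ be the corresponding set of points $w$. Distinct points of $\Omega$ have distinct $u$-coordinates, and $\#\Sigma\le2\,\#\Omega$.

**Step 3: the induction.** A *system of length $j$*, for $2n\le j\le c$, is a tuple $Q=(Q_1,\dots,Q_j)$ of integer polynomials that begins with (8). Its degrees must be $O(1)$ and its coefficients of size $B^{O(1)}$. It *captures* $w\in\Omega$ if $Q(w)=0$ and $dQ(w)$ has rank $j$. The system (8) captures all of $\Omega$. A system of length $c$ captures $O(1)$ points, by Bézout.

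*Claim. If $Q$ has length $j<c$, then all but $O(1)$ of the points it captures are captured by one of $\ll N^\kappa B^\varepsilon$ systems of length $j+1$.*

Granting the claim, we get $\#\Sigma\ll(N^\kappa B^\varepsilon)^c$. Now use $N\ll(Dh_0)^\kappa$, apply (7) with $\varepsilon'$ small in terms of $\varepsilon$, and rescale $\varepsilon$. This proves the proposition.

**Step 4: proof of the claim.** Put $m=c-j$. At a captured point, the differentials of (8) and the $dy_{ik}$ span the cotangent space. So there is a set $I$ of $m$ of the $y$-coordinates such that $\mathcal J=\det\partial(Q,y_I)/\partial w$ is nonzero there. We treat each $I$ separately.

The set
$$W=\{w\in\mathbb R^c:Q(w)=0,\ \mathcal J(w)\ne0\}$$
is a real analytic manifold with $O(1)$ components and local coordinates $y_I$. For $i\in I$, let $\xi_i$ be the field $\xi_R$ with $R=(Q,y_{I\setminus\{i\}})$. On $W$ it equals $\pm\mathcal J\,\partial/\partial y_i$.

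Suppose that an integer polynomial $\Psi$, of bounded degree and with coefficients of size $B^{O(1)}$, vanishes at $w$ but not identically near $w$ on $W$. Its order of vanishing $k$ is bounded, by Bézout. Some $\Psi'=\xi_{i_1}\cdots\xi_{i_{k-1}}\Psi$ vanishes to order exactly one at $w$ on $W$, and then $(Q,\Psi')$ captures $w$. Each $\Psi$ gives $O(1)$ such systems. So it suffices to find $\ll N^\kappa B^\varepsilon$ polynomials $\Psi$ that together serve for all but $O(1)$ points of $\Omega\cap W$.

*Case 1: $u$ is constant near $w$ on $W$.* Then $u$ is constant on the component of $w$. This accounts for $O(1)$ points of $\Omega$.

*Case 2: $u$ is not locally constant, but all $\xi_iu_l$ vanish at $w$.* Take for $\Psi$ one of the $\xi_iu_l$ that does not vanish identically near $w$.

*Case 3: some $\xi_iu_l(w)\ne0$.* This number and $\mathcal J(w)$ are algebraic, of bounded degree and multiplicative height $B^{O(1)}$. Both therefore have absolute value at least $B^{-O(1)}$. So Lemma 11(b) applies to the trajectory $w(t)$ of $\xi_i$.

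Let $A$ be as in Lemma 12, and put $\tau=B^{-A'}/N$ with $A'$ a sufficiently large constant. On $|t|\le\tau$ the trajectory is holomorphic and satisfies
$$|w(t)-w|\le B^{-A},\qquad\|\lambda(w(t))\|\le1-2/N,\qquad\mathcal J(w(t))\ne0 .$$
For real $t$ it lies in $W$.

The functions $t\mapsto e^{-N}F_\nu(\lambda(w(\tau t)))$ are bounded by $1$ on the unit disc. By Lemma 11(b), one of them has a Taylor coefficient, of order $k\le N$, with absolute value at least
$$e^{-2N}\tau^k/k!\ge e^{-O(N^2)}.$$
If this function is bounded by $\epsilon_1\le1$ on $[0,1/2]$, the two-constants theorem bounds it by $\epsilon_1^{c_0}$ on $|t|=3/4$, with an absolute constant $c_0>0$. Cauchy's inequality then forces $\epsilon_1\ge e^{-O(N^2)}$. Thus there is a number $\zeta=e^{-O(N^2)}$, independent of $w$, such that
$$|F_\nu(\lambda(w(t_0)))|\ge\zeta\quad\text{for some }\nu\text{ and some real }t_0\in[0,\tau].\tag{9}$$

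By Lemma 11(a) and Cauchy's inequality on lines through the origin, the homogeneous part of $F_\nu$ of degree $k$ is bounded by $e^N(1-1/N)^k$ on $\|z\|\le1-2/N$. So there are Taylor polynomials $F_\nu^\flat$ of degree $O(N^3)$ that approximate the $F_\nu$ there to within $\zeta/(10r)$. Define a real polynomial on $\mathbb R^c$ by
$$\Phi=\sum_{\nu=1}^r|F_\nu^\flat\circ\lambda|^2 .$$
All the $F_\nu$ vanish at $\lambda(w)$, so $\Phi(w)\le\zeta^2/100$. By (9), $\Phi(w(t_0))>\zeta^2/2$.

By Sard's theorem, choose a regular value $\zeta'\in(\zeta^2/4,\zeta^2/2)$ of $\Phi|_W$. The set
$$Y=W\cap\{\Phi=\zeta'\}\cap[-2B,2B]^c$$
does not depend on $w$. It has dimension less than $m$, and the degrees of its defining polynomials sum to $O(N^3)$. By the intermediate value theorem, the real trajectory through $w$ meets $Y$ within distance $B^{-A}$ of $w$.

Lemma 12 now gives $\ll N^\kappa B^\varepsilon$ nonzero polynomials $\Psi(y_I)$ such that each point in Case 3 is a zero of one of them. None vanishes on an open subset of $W$, because $y_I$ is a system of local coordinates. This proves the claim and Proposition 9. ∎

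## 7. Proofs of Theorems B and C

### 7.1 Separating branches

The transversal $Z'$ may cross itself. The next lemma deals with this.

**Lemma 13.** *Let $\nu:Y\to S$ be finite and unramified, and measure degrees on $Y$ by $\nu^*\mathcal O(1)$. Let $A\subset Y$ be a subvariety of degree at most $D$. There are $O(D^\kappa)$ irreducible subvarieties $A_\alpha\subset A$, of degree $O(D^\kappa)$, with the following property. Every irreducible subvariety $Z\subset A$ lies in some $A_\alpha$ such that $A_\alpha\to\nu(A_\alpha)$ is an isomorphism of analytic germs at a general point of $Z$. The constants do not depend on $\nu$.*

*Proof.* Start with the components of $A$. Let $A_0$ be one of them, of degree $D_0$. Then $\deg\nu(A_0)\le D_0$. Some form of degree at most $D_0$ vanishes on the singular locus of $\nu(A_0)$ but not on $\nu(A_0)$. For example, take a partial derivative of the equation of a generic projection to a hypersurface. By Bézout, the zero set of this form on $A_0$ has degree at most $D_0^2$. Add its components to the list and repeat. The process ends after at most $n$ steps.

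Given $Z$, choose $A_\alpha\supset Z$ of least dimension. For a general point $a\in Z$, the point $\nu(a)$ is smooth on $\nu(A_\alpha)$. The map $\nu$ embeds the germ of $A_\alpha$ at $a$ into this smooth germ, which has the same dimension. It is therefore an isomorphism of germs. ∎

### 7.2 The proofs

*Proof of Theorem C.* Let $Z$ be a maximal special subvariety of $V$ with $\mathfrak d(Z)\le\mathcal H$, and choose a lift meeting $\mathcal F$. By (F4) and (3), $\mathrm{ht}(\mathfrak m)\ll D^\kappa$. There are thus $O(D^\kappa)$ possibilities for $M$. Fix one, and use the notation of Lemma 8.

Put $S_1=(\Gamma\cap M(\mathbb Q))\backslash X_1$. Addition induces a morphism $\psi:S_1\times S_2\to S$, which extends to the Baily–Borel compactifications [KK]. The map $\nu=\psi([a_1],\cdot)$ is the normalisation of $Z'$. It is finite and unramified. Let
$$A=\{s_2\in S_2:\psi(S_1\times\{s_2\})\subset V\}.$$

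The variety $V$ is cut out by forms of degree $D$. So $A$ is cut out by the restrictions of their pullbacks to the slices $\{s_1\}\times\overline S_2$. These are sections of line bundles numerically equivalent to $\nu^*\mathcal O(D)$. Bézout gives
$$\deg A\le D^n\deg Z'\ll D^\kappa .$$
Apply Lemma 13 to $A$, and put $V_\alpha=\nu(A_\alpha)$.

Write the lift of $Z$ as $X_1+x_2$, and let $a\in A$ be the image of $x_2$. Then $P_Z=\nu(a)$. Choose $\alpha$ so that $A_\alpha\to V_\alpha$ is an isomorphism of germs at $a$. We claim that $P_Z$ is rigid in $V_\alpha$.

Otherwise, after translation by $\Gamma$, there is an algebraic arc in $\pi^{-1}(V_\alpha)$ through $a_1+x_2$. By the isomorphism of germs, it has the form $a_1+x_2(t)$, with $\pi(X_1+x_2(t))\subset V$. The arc $x_2(t)$ lies in an irreducible algebraic curve $\mathcal Y\subset\check X_2$. The analytic component of $X\cap(\check X_1\times\mathcal Y)$ that contains all the sets $X_1+x_2(t)$ is then an irreducible algebraic subvariety of $\pi^{-1}(V)$. It contains the lift of $Z$ and has larger dimension. By (F3), this contradicts the maximality of $Z$.

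By Lemma 8, $\mathfrak d(P_Z)\ll D^\kappa\mathcal H$. Proposition 9, applied to each $V_\alpha$, leaves $\ll_\varepsilon D^{\kappa_\varepsilon}\mathcal H^\varepsilon$ possibilities for $P_Z$. By Bézout, the fibres of $\nu$ have at most $\deg Z'\ll D^\kappa$ points. Since $a$ determines $Z$, the theorem follows. ∎

*Proof of Theorem B.* Let $Z$ be a maximal special subvariety of $V$. Its conjugates over $k$ are maximal special subvarieties of $V$ with the same Galois degree. There are at least $[E(Z):E]/[k:E]$ of them. Theorem C with $\mathcal H=\mathfrak d(Z)$, together with (F4), gives
$$\mathfrak d(Z)=[E(Z):E]\deg Z\ll_\varepsilon[k:\mathbb Q]\,D^{\kappa_\varepsilon}\,\mathfrak d(Z)^\varepsilon .$$
Rearranging and rescaling $\varepsilon$ gives $\mathfrak d(Z)\ll_\varepsilon D^{\kappa_\varepsilon}[k:\mathbb Q]^{1+\varepsilon}$. Theorem A gives the bound for $\Delta(Z)$. Finally, apply Theorem C again, with $\mathcal H$ equal to the bound just obtained for $\mathfrak d(Z)$, to count the maximal special subvarieties. ∎

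### 7.3 Arbitrary Shimura varieties

Theorem C, and the assertions of Theorem B that do not mention $\Delta$, hold for a connected component $S_0$ of any Shimura variety. This includes $\mathcal A_g$ and $Y(1)^n$.

Choose finite Shimura coverings $S_0\leftarrow Y\xrightarrow{\nu}S$ over a number field, with $S$ as in §1.1 and $\nu$ étale. They change degrees and Galois degrees by bounded factors. Every maximal special subvariety of $V\subset S_0$ is the image of a maximal special subvariety $Z$ of its preimage $A\subset Y$. Choose $A_\alpha\supset Z$ as in Lemma 13.

Then $\nu(Z)$ is maximal special in $\nu(A_\alpha)$. Indeed, suppose that $\nu(Z)\subset Z_1\subset\nu(A_\alpha)$ with $Z_1$ special. By the isomorphism of germs, a component of $\nu^{-1}(Z_1)$ containing $Z$ lies in $A_\alpha$, so it equals $Z$.

Thus Theorem C and the degree bound (F4) pass to $S_0$. The deduction of Theorem B from them is unchanged.
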